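# Four-coloring H-free graphs: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chudnovsky, Spirkl and Zhong proved that 4-precoloring extension is solvable in polynomial time on $P_6$-free graphs. We extend this to $(P_6+rP_2)$-free graphs for every fixed $r$, and show that 4-coloring is NP-complete on $(P_6+P_3)$-free graphs. More generally, we determine the complexity of 4-coloring, 4-precoloring extension and list 4-coloring on $H$-free graphs for every graph $H$.

## 1. Introduction

A graph is *$H$-free* if it has no induced subgraph isomorphic to $H$. We write $P_t$ for the $t$-vertex path, $+$ for disjoint union, and $rH$ for $r$ disjoint copies of $H$.

**Previous results.** See [16] for a recent summary.

- 4-Coloring is NP-complete on $H$-free graphs if $H$ is not a disjoint union of paths [8, 14], or if $H=P_7$ [13]. List 4-Coloring is NP-complete for $H=P_6$ [11].
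- 4-Precoloring Extension is polynomial for $H=P_6$, by Chudnovsky, Spirkl and Zhong [6]. This completed the classification for connected $H$.
- List $k$-Coloring is polynomial for $H=P_5+rP_1$ [7, 12] and for $H=rP_3$ [3].

To our knowledge, all four-color cases not implied by these results were open, the smallest being $H=P_4+P_2$. We settle all of them.

**Theorem 1.** *4-Coloring and 4-Precoloring Extension are solvable in polynomial time on $H$-free graphs if, for some $r$, $H$ is an induced subgraph of*
$$P_6+rP_2,\qquad rP_4,\qquad\text{or}\qquad P_5+P_3+rP_1 .$$
*For every other $H$, both problems are NP-complete.*

**Theorem 2.** *List 4-Coloring is solvable in polynomial time on $H$-free graphs if, for some $r$, $H$ is an induced subgraph of $P_5+rP_2$, $rP_4$ or $P_5+P_3+rP_1$. For every other $H$, it is NP-complete.*

We also obtain a result for three colors. List 3-Coloring was known to be polynomial for $H=P_7$ [1] and $H=P_6+rP_3$ [4], and quasi-polynomial for every union of paths [15]. The polynomial results did not cover $2P_4$.

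**Theorem 3.** *For every fixed $r$, List 3-Coloring is solvable in polynomial time on $rP_7$-free graphs.*

**Method and credit.** The main tool is a polynomial reduction to instances in which every small configuration has many non-interacting copies. It rests on a container lemma. Containers of this kind, quasi-polynomially many, appear in [9]. We obtain polynomially many by combining minimax with VC-dimension, an idea used in [2] for clique–stable set separation.

The use of a colored seed and of mixed vertices follows [6], whose theorem we also call as a subroutine. The chains in Claim 4.3 are in the spirit of [5]. Joining vertices with disjoint lists in hardness proofs is a standard device, used for instance in [11].

## 2. Preliminaries

Lists $L(v)$ are subsets of $[4]=\{1,2,3,4\}$, and colorings are proper. A vertex is *fixed*, *small* or *big* if its list has size $1$, $2$ or at least $3$, respectively. Small and big vertices are *active*. An edge is *relevant* if the lists of its ends intersect. Two 2-subsets of $[4]$ *cross* if they are neither equal nor complementary.

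A vertex outside a set $B$ is *complete* to $B$ if it is adjacent to all of $B$, *anticomplete* to $B$ if it is adjacent to none of $B$, and *mixed* on $B$ otherwise. A vertex mixed on a connected set is mixed on one of its edges. A *module* is a set on which no vertex is mixed. A *co-component* is a component of the complement, and a *join* is a graph with at least two co-components. We write $N(B)$ for the set of neighbors of $B$ outside $B$, and $N[B]=B\cup N(B)$.

To *solve* $(G,L)$ is to find an $L$-coloring if one exists. To *weakly solve* it is to find, if an $L$-coloring exists, a 4-coloring that agrees with $L$ on the fixed vertices. Weak solving suffices for precoloring extension. Outputs can be checked and running times capped, so **in analyzing an algorithm we may assume that an $L$-coloring exists**.

We use the following known facts.

- **(K1)** Binary constraints on variables with at most two values can be solved in polynomial time (2-SAT).
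- **(K2)** List 4-Coloring of $P_5$-free graphs [12], List 3-Coloring of $P_7$-free graphs [1], and 4-Precoloring Extension of $P_6$-free graphs [6] are polynomial.
- **(K3)** If a connected graph with at least two vertices is not a join, its maximal proper modules partition its vertex set [10]. They can be found in polynomial time.
- **(K4)** A finite set system of VC-dimension at most $d$ has at most $(n+1)^d$ traces on any $n$ points (Sauer–Shelah). For every probability measure on its points and every $\varepsilon>0$, it has an *$\varepsilon$-approximation* of size bounded in terms of $d$ and $\varepsilon$ [18]. This is a multiset of points in which the frequency of each set is within $\varepsilon$ of its measure.

Throughout, $r\ge1$ is fixed. Every class for which we give an algorithm is $P_h$-free for some constant $h\geq 8$, and $r'P_7$-free for some constant $r'$.

## 3. Generic instances

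**Lemma 4 (containers).** *For all $d,s,m$ there is $b$ with the following property. Let $\Gamma$ be a graph whose neighborhoods form a set system of VC-dimension at most $d$. Let $\mathcal F$ be a family of nonempty vertex sets of size at most $s$. Suppose that among any $m$ members of $\mathcal F$, repetitions allowed, some two are joined by an edge. Then for every stable set $I$ there is a set $W$ of at most $b$ vertices such that*
$$\{v : N(v)\cap W=N(i)\cap W\text{ for some }i\in I\}\tag{1}$$
*includes no member of $\mathcal F$.*

*Proof.* Say that $W$ *excludes* $F$ if $F$ is not a subset of (1). Every superset of $W$ then excludes $F$ too. Put $\delta=(ms)^{-2}$.

We first show that there is a constant $w$ such that, for every probability measure $\mu$ on $\mathcal F$, some set of at most $w$ vertices excludes a subfamily of measure at least $\delta/4$.

Two independent $\mu$-random members are joined by an edge with probability at least $m^{-2}$. Let $\nu$ be the distribution of a uniformly random vertex of a $\mu$-random member. Two independent $\nu$-random vertices are adjacent with probability at least $\delta$. Call $v$ *heavy* if $\nu(N(v))\ge\delta/2$. Then the heavy vertices have $\nu$-measure at least $\delta/2$.

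If some $i\in I$ has $\nu(N(i))\ge\delta/4$, take $W=\{i\}$. Since $I$ is stable, this excludes every member meeting $N(i)$. Otherwise let $W$ be the support of a $\delta/10$-approximation for $\nu$. No heavy vertex has the same neighbors in $W$ as a vertex of $I$, so $W$ excludes every member containing a heavy vertex. This proves the assertion.

By the minimax theorem, there is a probability measure $\rho$ on the sets $W$ of size at most $w$ such that, for every $F\in\mathcal F$, the set
$$R_F=\{W: W\text{ excludes }F\}$$
has $\rho$-measure at least $\delta/4$.

The system $(R_F)_{F\in\mathcal F}$ has bounded VC-dimension. Indeed, which of $W_1,\dots,W_n$ exclude $F$ is determined by the neighborhoods in $W_1\cup\dots\cup W_n$ of the vertices of $F$. So if these $n$ points are shattered, then $2^n\le(nw+1)^{ds}$.

A $\delta/8$-approximation for $\rho$ of bounded size therefore exists, and it meets every $R_F$. The union of its members is the required set. ∎

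From now on an instance $(G,L)$ may carry a distinguished set $S$ of at most six fixed vertices. Unless stated otherwise, $S=\emptyset$.

A *copy* of $U\subseteq V(G)$ is an isomorphism $u\mapsto u'$ from $G[U]$ to an induced subgraph of $G$ such that $L(u')\supseteq L(u)$ and $N(u')\cap S=N(u)\cap S$ for all $u\in U$. Copies $u\mapsto u_i$ $(1\le i\le m)$ are *separated* if, for all $u,v\in U$ and $i\ne j$,

- $u_iv_j\notin E(G)$ whenever $L(u)\cap L(v)\ne\emptyset$, and
- $u_i\ne v_j$ whenever $u$ is active.

An instance is *$(s,m)$-generic* if:

1. no list is empty, and the color of a fixed vertex is in no neighbor's list;
2. the active vertices induce a connected graph, which we always denote by $A$;
3. every set of at most $s$ vertices has $m$ separated copies.

**Lemma 5.** *Fix $h,s,m$. In a hereditary class of $P_h$-free graphs, solving arbitrary instances reduces in polynomial time to solving $(s,m)$-generic instances with the same set $S$. The same holds for weak solving.*

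*Proof.* Repeatedly delete the colors of fixed vertices from their neighbors' lists, and fail if a list becomes empty. Treat each component of the active vertices separately, together with all the fixed vertices. The resulting colorings can be combined, since they agree on the fixed vertices. So assume that conditions 1 and 2 hold. If condition 3 holds too, call the algorithm for generic instances.

Otherwise, find by exhaustive search a set $U$ violating condition 3. Define $\Gamma$ on $V(G)\times[4]$ by joining $(v,c)$ to $(v,c')$ for $c\ne c'$, and $(u,c)$ to $(v,c)$ for $uv\in E(G)$. An $L$-coloring $\varphi$ gives a stable set $I=\{(v,\varphi(v)):v\in V(G)\}$. Each copy of $U$ gives a set $\{(u',c):u\in U,\ c\in L(u)\}$ of size at most $4s$. Since there are no $m$ separated copies, among any $m$ of these sets some two are joined by an edge.

We check that $\Gamma$ has bounded VC-dimension when $G$ is 4-colorable. A large set shattered by neighborhoods in $G$ contains a large stable set $B$. For each pair in $B$, choose a vertex whose neighbors in $B$ are exactly that pair. By Ramsey's theorem, there are $h$ vertices of $B$ for whose pairs all the chosen vertices have one color. This yields an induced $P_h$, a contradiction. Thus $G$ has VC-dimension at most some constant $d$. The neighborhoods of $\Gamma$ then have at most $4(n+1)^d+4n$ traces on any $n$ vertices, so their VC-dimension is bounded too.

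Now apply Lemma 4. The set (1) is determined by $W$ and a family of subsets of $W$, so we can list polynomially many candidates $C$ for it. For each candidate put $L'(v)=\{c\in L(v):(v,c)\in C\}$. Recurse on those $L'$ in which $U$, with its present lists, has no copy. Every $L$-coloring is an $L'$-coloring for one of them.

There are boundedly many types of $U$, a type recording the induced graph, the lists and the adjacency to $S$. Each recursive step eliminates all copies of a type that had a copy. Shrinking lists and deleting vertices never create copies. So the recursion has bounded depth. ∎

**Proof of Theorem 3.** Take a $(7,r)$-generic instance with lists in $[3]$. Any two active lists intersect, so $r$ separated copies of an induced $P_7$ in $A$ would induce $rP_7$. Thus $A$ is $P_7$-free, and (K2) applies. ∎

**Corollary 6.** *List 4-Coloring is polynomial on $rP_7$-free joins.*

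*Proof.* Split the vertices into two nonempty sets complete to each other. Guess the two disjoint sets of colors they use, and apply Theorem 3 to each. ∎

**Models.** Below, "generic" means $(s,m)$-generic for sufficiently large constants $s$ and $m$. By Ramsey's theorem, every set $U$ of at most $s$ active vertices then has a *model*: a sequence of $r+5$ separated copies such that, for $i<j$, adjacency of $u_i$ and $v_j$ depends only on $(u,v)$.

Given a model, call $u\in U$ *exposed* if some $u_i$ has a neighbor in another copy of $U$. The definitions give two facts.

- **(E1)** If $u_iv_j$ is an edge and $i\ne j$, then $u$ and $v$ are exposed small vertices with complementary lists. In particular, big vertices are never exposed.
- **(E2)** If $u$ is exposed, some vertex $q$ of the first or last copy is adjacent to all of $u_2,\dots,u_{r+4}$. It is a copy of a vertex with list $[4]\setminus L(u)$. We call $q$ a *witness* for $u$.

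## 4. Excluding $P_6+rP_2$ or $P_5+rP_2$

**Proposition 7.** *The following problems are polynomial:*

*(a) 4-Precoloring Extension on $(P_6+rP_2)$-free graphs;*

*(b) List 4-Coloring on $(P_5+rP_2)$-free graphs.*

We prove both together, writing $H$ for the excluded graph. In case (a), by (K2) we may assume that some set $S$ induces a $P_6$, and we try all its colorings. In case (b), $S=\emptyset$. By Lemma 5 it suffices to weakly solve a generic instance in case (a), and to solve one in case (b).

By Corollary 6, assume that $A$ has at least two vertices and is not a join. Call its maximal proper modules *parts*. Two parts are complete or anticomplete to each other. Neighborhoods of parts are taken in $A$.

**Claim 4.1.** *Either we can solve the instance, or there is a set $U_0$ of at most five active vertices that contains an exposed vertex in every model of every superset of $U_0$.*

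*Proof.* In case (b), apply (K2) if $A$ is $P_5$-free. Otherwise let $U_0$ induce a $P_5$. If it had no exposed vertex, its copies would contain $H$.

In case (a), let $L_0(v)\supseteq L(v)$ be the set of colors not used on the neighbors of $v$ in $S$. Suppose $A$ has an induced path $v\,u\,u'$ with $L_0(u)\cap L_0(u')\not\subseteq L_0(v)$. Then some $p\in S$ is adjacent to $v$ but not to $u$ or $u'$. If none of $v,u,u'$ is exposed in a model, the path
$$u'_2\,u_2\,v_2\,p\,v_3\,u_3\,u'_3$$
and $r$ further copies of $uu'$ induce $P_7+rP_2$. So $U_0=\{v,u,u'\}$ works.

Suppose there is no such path. Then for each color $c$, every component of $A[\{v:c\in L_0(v)\}]$ is a module. Put $T=\bigcap_{v\in A}L_0(v)$.

If $|T|\ge3$, say $T\supseteq[3]$, then the active vertices with $4\in L(v)$ have no neighbor in $S$. They form a stable set, since $r$ separated copies of an edge among them would induce $H$ with $S$. Color them all $4$, which is safe, and apply Theorem 3 to the rest.

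Now let $|T|\le2$. For $c\notin T$ the modules above are proper, so no edge between different parts has $c$ in both lists. Thus parts interact only through the colors of $T$. Each part has a vertex complete to it, and so uses at most three colors. Theorem 3 tells us with which sets of at most three colors it can be colored.

Color and delete the parts that have such a coloring avoiding $T$. Then color and delete the parts with no remaining neighbor. Every remaining part must use exactly one color of $T$, and (K1) finishes the job. ∎

Assume from now on that $U_0$ exists.

**Claim 4.2.** *In a model of $U$, let $B\subseteq U$ be connected and let $v\in U\setminus B$ be exposed. Suppose the exposed vertices of $B$, if any, all have the same list, and this list crosses $L(v)$. Then $v$ is not mixed on $B$.*

*Proof.* Otherwise there is an induced path $v\,u\,u'$ with $u,u'\in B$. Let $q$ be a witness for $v$. By (E1), the path $u'_2u_2v_2q\,v_3u_3u'_3$ and the edges $u_iu'_i$ for $4\le i\le r+3$ induce $P_7+rP_2$. ∎

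**Claim 4.3.** *Every set $U$ of at most $4h$ active vertices has a superset with a model in which every edge of $U$ between different parts has an exposed end.*

We call this a *good model for $U$*.

*Proof.* Let $ab$ be an edge between different parts. Put $B_0=\{a,b\}$, and obtain $B_{t+1}$ from $B_t$ by adding all vertices of $A$ mixed on it. The final set is a module meeting two parts, so it is all of $A$.

A vertex of $B_t\setminus B_{t-1}$ with $t\geq2$ is mixed on $B_{t-1}$ but not on $B_{t-2}$. Working backwards from any $w\notin B_0$, we therefore find a *chain* $a,b,w_1,\dots,w_t=w$ with $w_j\in B_j\setminus B_{j-1}$, as follows. The vertex $w_1$ is mixed on $\{a,b\}$. Among its predecessors, each later $w_j$ is adjacent either only to $w_{j-1}$, or to all except $w_{j-1}$.

Consecutive vertices of the first kind form an induced path. Five vertices of the second kind would include three that form a $K_5$ with $a,b$. Hence $t\le5h$.

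Add to $U$ the set $U_0$, and a chain from each edge of $U$ between different parts to each vertex of $U_0$. Take a model of this bounded set. Suppose both ends of such an edge are unexposed. Claim 4.2, applied along its chains, shows that all of $U_0$ is unexposed, a contradiction. ∎

Let $M$ be a part containing a big vertex $z$. Every $x\in N(M)$ is exposed in any good model for a set containing $z$ and $x$. In particular $x$ is small, so parts containing big vertices are pairwise anticomplete.

Call $M$ *closed* if no relevant edge leaves $N[M]$, and *open* otherwise. For an open $M$, fix a relevant edge $uu'$ with $u\in N(M)$ and $u'\notin N[M]$.

**Claim 4.4.** *Let $M$ be open. In a good model for a set containing $z,u,u'$, no exposed neighbor of $z$ has a list crossing $L(u)$.*

*Proof.* Suppose $a$ is such a neighbor. We use Claim 4.2 repeatedly. Since $u'$ is mixed on $\{z,u\}$ and $uu'$ is relevant, $u'$ is unexposed or has list $L(u)$. Hence $a$ is complete to $\{z,u,u'\}$, and so $a\in N(M)$. Now $u'$ is mixed on $\{z,a\}$, so $u'$ is unexposed.

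Let $M'$ be the part containing $u'$. It is anticomplete to $M$. Given $w\in N(M)\cup N(M')$, take a good model for $\{z,u,u',a,w\}$. In it $a$ is exposed, so $u'$ is unexposed as above, and therefore $w$ is exposed. The list $L(w)$ crosses $L(u)$ or $L(a)$. So $w$ is complete to $\{z,u,u'\}$ or to $\{z,a,u'\}$.

It follows that $N(M)=N(M')$. Then $M\cup M'$ is a proper module, contrary to the maximality of $M$. ∎

Thus every list in $N(M)$ is $L(u)$ or its complement. Call an open part *two-sided* if both lists occur in $N(M)$, and *one-sided* otherwise.

Let $M$ be two-sided, let $z\in M$ be big, and let $T\subseteq L(z)$ be one of these two lists. The component $D$ of $A[\{v:L(v)\cap T\ne\emptyset\}]$ containing $z$ is called a *$T$-region*. It contains a vertex $x\in N(M)$ with list $T$. Put $D_0=\{v\in D:L(v)=T\}$.

**Claim 4.5.** *(i) Adjacent vertices of $D\setminus D_0$ have a common neighbor in $D_0$.*

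*(ii) If $T'$ crosses $T$, every $T'$-region is disjoint from $D$ and anticomplete to $D$.*

*Proof.* We start with an observation. Let $B$ be a connected set containing $z$, and take a good model for a set containing $B\cup\{u,u'\}$. Suppose no exposed vertex of $B$ has list $[4]\setminus T$. Then all exposed vertices of $B$ have list $T$. Indeed, take a shortest path in $B$ from $z$ to a counterexample $a$. By Claim 4.2, $a$ is complete to the rest of this path, contrary to Claim 4.4.

(i) Let $w,w'\in D\setminus D_0$ be adjacent. Apply the observation to the union of induced paths in $D$ from $z$ to $w$ and to $w'$. Both $w$ and $w'$ are unexposed, so they lie in the same part $M'$. The set $D$ is connected and meets two parts, so some $y\in D\setminus M'$ is complete to $M'$. The same argument applied to the edge $yw$ gives $y\in D_0$.

(ii) Let $D'$ be a $T'$-region, with corresponding vertices $z'$ and $x'$. Suppose $p\in D$ and $p'\in D'$ are equal or adjacent. Take induced paths from $z$ to $p$ in $D$ and from $z'$ to $p'$ in $D'$. Take a good model for these paths, $x'$, and the edges $uu'$ fixed for the two parts.

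By the observation, exposed vertices on the first path have list $T$, and those on the second have list $T'$. So the observation also applies to $z$ and the connected set formed by both paths and $x'$. But $x'$ is exposed and has list $T'$, a contradiction. ∎

Let $F_T$ be the set of fixed vertices with a color in $T$. In case (a), call $B\subseteq D$ *feasible* if the coloring of $F_T$ extends to $B\cup F_T$ using only the colors of $T$, ignoring the lists on $B$. In case (b), call $B$ *feasible* if it has an $L$-coloring using only the colors of $T$.

**Claim 4.6.** *If $B\subseteq D\setminus D_0$ is minimal such that $D_0\cup B$ is infeasible, then $|B|\le2$.*

*Proof.* The graph $G[D\cup F_T]$ is $P_6$-free in case (a) and $P_5$-free in case (b). For if $\Pi$ were such a path, take $r+1$ separated copies of $V(\Pi)\cup\{z,x\}$. All lists on $\Pi$ meet $T\subseteq L(z)\cap L(x)$. So the first copy of $\Pi$ and the other copies of $zx$ induce $H$.

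If $B$ contains an edge, that edge lies in a triangle with a vertex of $D_0$, and so $|B|\le2$. Assume $B$ is stable. Infeasibility is witnessed by an induced odd cycle, or by an induced path of the wrong parity between two vertices whose colors are forced. Such a cycle has at most five vertices. Such a path has at most five vertices and both ends in $F_T$ in case (a), and at most four vertices in case (b). In each situation the witness contains at most two vertices of $B$. ∎

**The algorithm.** First shrink $L$ to lists $L'$ in two ways.

- If $M$ is closed, then $N[M]$ is a join, and it is a union of components of the graph of relevant edges. For each such component, compute an $L$-coloring by Corollary 6 and restrict the lists to it.
- Let $M$ be one-sided, with list $\{c,d\}$ on $N(M)$. If $M$ has an $L$-coloring avoiding both $c$ and $d$, restrict its lists to that coloring. Otherwise compute by Theorem 3 one $L$-coloring of $M$ avoiding $c$ and one avoiding $d$, as far as they exist. Keep at each vertex of $M$ only its colors in these colorings.

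An $L'$-coloring exists. In the last situation this is because every $L$-coloring is constant on $N(M)$, so $M$ can be recolored with one of the chosen colorings.

Next, for each vertex $v$ of each $T$-region, merge the colors of $L'(v)\cap T$, if there are any, into a single *value* $T$. The other colors of $L'(v)$ remain values. This is well defined by Claim 4.5(ii).

Every vertex now has at most two values. Indeed, a vertex with $|L'(v)|\ge3$ lies in a two-sided part. It lies in a $T$-region for each of the two complementary lists $T$ that is contained in its own list.

We require that adjacent vertices do not take the same unmerged color, and that in each $T$-region the set of vertices with value $T$ is feasible. This set always contains $D_0$, so by Claim 4.6 the requirements are binary constraints. An $L'$-coloring satisfies them, so (K1) finds a solution.

Finally, 2-color each of the feasible sets. Consider a vertex with value $T$ in a $T$-region $D$. Any active neighbor whose list meets $T$ lies in $D$, and by Claim 4.5(ii) no neighbor has a value crossing $T$. So the resulting coloring is proper. It agrees with $L$ on the fixed vertices, and in case (b) it is an $L$-coloring. This proves Proposition 7. ∎

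## 5. Excluding $rP_4$

**Proposition 8.** *List 4-Coloring is polynomial on $rP_4$-free graphs.*

In a generic instance, every induced $P_4$ of $A$ contains two vertices with disjoint lists, since otherwise its copies induce $rP_4$. This property survives shrinking lists.

If a big vertex has two adjacent neighbors with the same 2-element list, delete those two colors from its list. Delete each fixed vertex after removing its color from its neighbors' lists. Repeat both operations as long as possible. Then add all edges between vertices with disjoint lists, which does not change the $L$-colorings. The resulting graph, again called $G$, satisfies:

> $(\ast)$ No induced $P_4$ has three relevant edges.

Every edge at a big vertex is relevant. Theorem 3 remains available, because it can be applied without the added edges. Hence so does Corollary 6.

### Groups, atoms and blocks

Consider the components of the graph induced by the big vertices. A *group* $K$ is the union of all such components that have a given neighborhood. All vertices of $N(K)$ are small, and $G[K]$ is $P_4$-free. By (K2) we may assume $N(K)\ne\emptyset$.

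**(A1)** *If $u\in N(K)$ has a relevant edge to $u'\notin N[K]$, then $u$ is complete to $K$, and $u'$ is adjacent to every non-neighbor of $u$ in $N[K]$.*

If $u$ is not complete to $K$, it is mixed on an edge $zz'$ of $K$, and $u'uzz'$ contradicts $(\ast)$. If $v\in N(K)$ is adjacent to neither $u$ nor $u'$, take a neighbor $z\in K$ of $v$. Then $u'uzv$ contradicts $(\ast)$.

**(A2)** *Fix a color $c$. For $u\in N(K)$ with $c\in L(u)$, let $O_c(u)$ be the set of neighbors of $u$ outside $N[K]$ that are big or have $c$ in their list. These sets form a chain under inclusion.*

Suppose $u'\in O_c(u)\setminus O_c(v)$ and $v'\in O_c(v)\setminus O_c(u)$. By (A1), $uv$ is an edge. Then either $u'uvv'$, or $zuu'v'$ with $z\in K$, contradicts $(\ast)$.

**(A3)** *For distinct groups $K,K'$, the set $I=N(K)\cap N(K')$ is complete to $N[K]\setminus I$, and it receives at most two colors in every $L$-coloring of $G$.*

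The first statement is (A1) with $u'\in K'$. If $I$ receives three colors, then $N[K]\setminus I$ is stable, which forces $N(K)=I$. Likewise $N(K')=I$, so $K=K'$.

An *atom* is a co-component of such a set $I$. By (A3), an atom meeting $N(K)$ is a co-component of $G[N[K]]$. In particular, distinct atoms are disjoint. An atom is a *pivot* if it is stable and its lists have a common color. Otherwise it is *thick*.

A thick atom uses at least two colors, so each $N(K)$ contains at most one thick atom. By the preprocessing, a thick atom has at least two different lists.

We define two kinds of *blocks*, each divided into a *rim* and a *core*.

- If $N(K)$ contains no thick atom, then $N[K]$ is a *simple block*, with rim $N(K)$ and core $K$.
- For a thick atom $C$, the union $B$ of all sets $N[K]$ containing $C$ is a *thick block*, with rim $C$ and core $B\setminus C$. The rim is complete to the core.

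**(A4)** *Let $u$ be a small core vertex of a thick block $B$, with a relevant edge to $u'\notin B$. Then $u'$ is adjacent to every rim vertex $v$ whose list meets $L(u)$.*

The block contains at least two groups. Since $C\cup\{u\}$ needs three colors, (A3) shows that $u$ has neighbors in only one of them. Take $z$ in another and apply $(\ast)$ to $u'uvz$.

Such a vertex $v$ always exists, because the rim has two different lists. All big neighbors of the rim lie in $B$, so $u'$ is not big. Hence a small core vertex has neighbors in just one group of $G$. It follows that thick blocks contain no pivots, and that distinct blocks intersect only in pivots.

Call a vertex *loose* if it lies in no block. Every relevant edge lies inside a block or has a loose end. Otherwise it is an edge $uu'$ with $u\in N(K)\setminus N(K')$ and $u'\in N(K')\setminus N(K)$, and a path $zuu'z'$ with $z\in K$, $z'\in K'$ contradicts $(\ast)$.

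**Claim 5.1.** *A block can be solved in polynomial time, with any sublists of $L$.*

*Proof.* A thick block is a join. A simple block $N[K]$ is a join if $|K|=1$. It is also a join if $K$ is disconnected, by the first argument for (A1), with $u'$ in another component of $K$.

Otherwise $G[K]$ is connected and $P_4$-free, so it has at least two co-components. Guess the set of colors used on each. If all these sets have size at most two, use (K1).

If not, there are exactly two co-components $K_1,K_2$, using, say, $\{4\}$ and $[3]$. A vertex $u\in N(K)$ with no neighbor in $K_1$ is complete to $K_2$. Otherwise it is mixed on a non-adjacent pair $z,z'\in K_2$, and $uzz_1z'$ with $z_1\in K_1$ contradicts $(\ast)$. So the vertices of color $4$ are exactly $K_1$ and these vertices $u$. Apply Theorem 3 to the rest. ∎

### Blocks impose binary constraints

A *port* of a block $B$ is a pair $(c,P)$, where $c$ is a color and either

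- $P=N(w)\cap B$ for a loose vertex $w$ with $c\in L(w)$, or
- $P$ is a pivot contained in $B$.

A coloring *respects* the port if it does not use $c$ on $P$. A set of ports is *feasible* if some $L$-coloring of $B$ respects all of them.

**Claim 5.2.** *A minimal infeasible set of ports has at most two members.*

*Proof.* Suppose it contains three ports $(c_j,P_j)$, $j=1,2,3$. Let $\varphi_j$ be an $L$-coloring of $B$ respecting all its ports except the $j$th. Choose $u_j\in P_j$ with $\varphi_j(u_j)=c_j$, in the core if possible.

The vertex $u_j$ is small, say $L(u_j)=\{c_j,d_j\}$. For $k\ne j$ we have $\varphi_k(u_j)=d_j$, and if $c_j=c_k$ then $u_j\notin P_k$. On the vertices that receive at most two different colors from $\varphi_1,\varphi_2,\varphi_3$, the majority color defines a proper coloring respecting all the ports.

*Case 1: $u_1,u_2,u_3$ lie in the rim.* By (A1) and the definition of atoms, $u_j$ is complete to the core and to $B\setminus P_j$. So a vertex colored $c_j$ by $\varphi_j$ lies in $P_j$. Consequently:
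$$\text{if }\varphi_j(v)=c_j,\text{ then }\varphi_k(v)\ne c_j\text{ for both }k\ne j.\tag{2}$$
Each $u_k$ receives $d_k$ from two of the colorings. So (2) shows that $\{c_1,c_2,c_3\}$ and $\{d_1,d_2,d_3\}$ are disjoint. Also, if $c_j=c_k$ with $j\neq k$, then $u_ju_k$ is an edge, and the third coloring shows $d_j\ne d_k$.

Suppose $c_1=c_2=c_3=c$. Take a group $K\subseteq B$. By (A2) we may assume $O_c(u_3)\subseteq O_c(u_1)\cap O_c(u_2)$. If the third port comes from a loose vertex, then $u_1\in P_3$, a contradiction. If $P_3$ is a pivot, then a big vertex of another group is complete to the triangle $u_1u_2u_3$, contrary to (A3).

So either the $c_j$ are distinct, or we may number them so that $c_2=c_3\ne c_1$. In both cases
$$\{c_1,c_2,c_3,d_2,d_3\}=[4].$$

Color the core by $\varphi_1$ and the rim by majority. This respects all the ports, by the choice of $u_1$. Suppose a core vertex $z$ and an adjacent rim vertex $v$ both receive color $e$. Then $\varphi_1(z)=\varphi_2(v)=\varphi_3(v)=e$. By (2), $e\notin\{c_2,c_3\}$. Since $z$ is adjacent to $u_1,u_2,u_3$, also $e\notin\{c_1,d_2,d_3\}$. No such $e$ exists. So the coloring is proper, contradicting infeasibility.

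*Case 2: some $u_j$, say $u_1$, lies in the core.* Then $B$ is thick. By (A4), $P_1$ contains all rim vertices with $c_1$ in their list. Also $u_1$ is complete to the rim. So $\varphi_2$ and $\varphi_3$ avoid both colors of $T=L(u_1)$ on the rim. They therefore use both colors of $[4]\setminus T$ on the rim, and only colors of $T$ on the core.

We show that $\varphi_1$ does the same. For $j=2,3$ we have $\varphi_2(u_j)\ne\varphi_3(u_j)$. So $L(u_j)=T$ if $u_j$ is in the core, and $L(u_j)=[4]\setminus T$ otherwise.

If $u_2$ or $u_3$ is in the core, apply the argument for $u_1$ to that vertex. Otherwise both are in the rim. Then $c_2\ne c_3$, since $u_2\notin P_3$ and $u_3\notin P_2$ would contradict (A2). Hence $\varphi_1$ uses both colors of $[4]\setminus T$ on $u_2,u_3$, and only colors of $T$ on the core.

Thus every vertex of $B$ receives at most two different colors. The majority coloring contradicts infeasibility. ∎

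**The algorithm.** For each pivot $R$, fix a color $c_R$ common to its lists. By (A1) and (A3), every neighbor of $R$ with $c_R$ in its list is complete to $R$. So we may assume that $c_R$ is used on all of $R$ or on none of it. This leaves two colorings of $R$.

Take a two-valued variable for each pivot and each loose vertex. Values *activate* ports:

- giving a loose vertex $w$ the color $c$ activates $(c,N(w)\cap B)$ in every block $B$;
- using $c_R$ on all of $R$ activates $(c,R)$ for every $c\ne c_R$, in every block containing $R$;
- using $c_R$ on none of $R$ activates $(c_R,R)$ in those blocks.

Require adjacent loose vertices to differ, and the activated ports of each block to be feasible. By Claims 5.1 and 5.2, these are binary constraints computable in polynomial time, and they have a solution.

Given a solution, color each block so as to respect its activated ports. These colorings agree on the pivots. Every relevant edge lies in a block or has a loose end, so we obtain an $L$-coloring of $G$. This proves Proposition 8. ∎

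## 6. Excluding $P_5+P_3+rP_1$

**Proposition 9.** *List 4-Coloring is polynomial on $(P_5+P_3+rP_1)$-free graphs.*

Take a generic instance. By (K1) and (K2), assume that $A$ has a big vertex $z$ and an induced five-vertex path $\Pi$. We include $z$ in every model. It is unexposed, so $z_5,\dots,z_{r+4}$ serve as $r$ isolated vertices. Hence the union of copies $1,2,3,4$ and $r+5$ is $(P_5+P_3)$-free.

**Claim 6.1.** *After renaming colors, the following holds. Let $X$ and $Y$ be the sets of vertices with lists $\{1,2\}$ and $\{3,4\}$, and let $W=V(A)\setminus(X\cup Y)$. Then $A[W]$ is $P_3$-free, and $A-X$ and $A-Y$ are $P_5$-free.*

*Proof.* Suppose that for each of the three complementary pairs of lists, some induced $P_3$ of $A$ uses neither list. As $A$ is connected and not complete, $z$ lies in an induced three-vertex path $R$. Take a model of the union of these three paths, $R$ and $\Pi$.

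The second copy of $R$ has an edge to the third copy of $\Pi$, so some vertex of $R$ is exposed. Hence $R$ has an edge $tu$ with $t$ unexposed and $u$ exposed. If $q$ is a witness for $u$, then $t_2u_2q\,u_3t_3$ is an induced $P_5$. By (E1), it is anticomplete to the fourth copy of the $P_3$ avoiding $L(u)$ and its complement. This contradiction shows that we may assume $A[W]$ is $P_3$-free.

Suppose $A-X$ has an induced $P_5$, and take a model of this path and $z$. Its second and third copies are joined by an edge. By (E1), some vertex $u\in W$ is exposed. Copies of vertices of $W$ lie in $W$, so $u_2q\,u_3$ is an induced $P_3$ in $W$, where $q$ is a witness for $u$. This is a contradiction. The argument for $A-Y$ is the same. ∎

We now work in $A$ and use only the properties in Claim 6.1. They survive shrinking lists and deleting vertices, where fixed vertices are eliminated as in Section 5. Everything said below about $X$ also applies to $Y$, with the colors exchanged.

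Call the components of $A[W]$ *cells*. They are cliques, of size at most four. The graph $A[X]$ is bipartite. The *sides* of a component of $A[X]$ are its bipartition classes, an isolated vertex having one side. Two sets *touch* if an edge joins them. Apply the following rules as long as possible.

- **(R1)** If $w\in W$ touches both sides of a component of $A[X]$, delete $1$ and $2$ from $L(w)$.
- **(R2)** If $x$ is isolated in $A[X]$, and all its neighbors in $W$ touch one side $\Sigma\ne\{x\}$, delete $x$. It can later take the color of $\Sigma$.

Let $J$ be a component of $A-Y$. A component of $A[X]$ in $J$ is *shared* if it touches at least two cells.

**Claim 6.2.** *Every shared component of $J$ touches every cell of $J$.*

*Proof.* Suppose a shared component $D'$ does not. By connectivity, some component $D$ of $A[X]$ touches both a cell $Q$ that touches $D'$, and a vertex $v$ of a cell that does not. Contract $D$ to a vertex $d$. Contraction preserves $P_5$-freeness.

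Some $w\in Q$ is adjacent both to $d$ and to a vertex $x\in D'$, since otherwise $v,d$, two vertices of $Q$ and a vertex of $D'$ induce a $P_5$. The path $v\,d\,w\,x$ is induced, so every other neighbor of $x$ in $J$ is adjacent to $v$, $d$ or $w$. By (R1) it follows that $D'=\{x\}$.

It also follows that every neighbor of $x$ in $W\setminus Q$ is adjacent to $d$. Such a neighbor exists because $D'$ is shared. Using it in place of $w$ shows that all neighbors of $x$ in $W$ touch $D$.

By (R2) these neighbors do not all touch the same side of $D$, and they do not all lie in one cell. So two of them, $w_1$ and $w_2$, lie in different cells and touch opposite sides. Take a shortest path from $v$ to $\{w_1,w_2\}$ with interior in $D$, ending at $w_1$, say. Appending $x$ and $w_2$ gives an induced path on at least five vertices, a contradiction. ∎

Call $J$ a *junction* if it contains at least three cells. A cell is *plain* in $J$ if all its vertices touch the same sides of the shared components of $J$.

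**Claim 6.3.** *A junction has at most one non-plain cell.*

*Proof.* In a connected $P_5$-free graph, given two disjoint anticomplete connected sets, some vertex is complete to one of them. Otherwise the interior of a shortest path between them extends, by two vertices at each end, to an induced path. With (R1), this shows that $J$ contains at most one component of $A[X]$ that has an edge.

Suppose $Q_1,Q_2$ are non-plain. For $i=1,2$, choose a side $\Sigma_i$ of a shared component, $x_i\in\Sigma_i$ and $w_i,w_i'\in Q_i$, such that $x_iw_i$ is an edge and $w_i'$ does not touch $\Sigma_i$. No vertex of $X$ is mixed on two cells, as this gives a $P_5$. In particular $x_1\neq x_2$.

Suppose $x_2$ is isolated in $A[X]$. By Claim 6.2 it is complete to every cell of $J$ other than $Q_2$. Then $x_1$ is complete to $Q_2$, since otherwise it is anticomplete to $Q_2$ and $w_2'w_2x_2w_1x_1$ is an induced path. Take $w_3$ in a third cell. According as $x_1w_3$ is an edge or not, $w_2'x_1w_3x_2w_1'$ or $w_3x_2w_1x_1w_2'$ is an induced $P_5$, a contradiction.

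By symmetry, neither $x_i$ is isolated in $A[X]$, so both lie in the same component $D$. By (R1) and the choice of $w_i,w_i'$, no vertex of $D$ is complete to $Q_1$ or to $Q_2$. This contradicts the first sentence of the proof, applied to $A[Q_1\cup Q_2\cup D]$. ∎

**Pieces.** In each junction of $A-Y$ or $A-X$, choose one cell as the *owner*, taking the non-plain cell if there is one. The other cells are *guests*. Delete all edges between $X$ and $Y$, and all edges between the guests and the shared components of each junction. Call the resulting components *pieces*.

An *end* of a piece is a pair consisting of one of its cells and a junction containing that cell. It is an *owner end* or a *guest end*.

Each cell lies in one component of $A-X$ and one of $A-Y$. So the cells of a piece, if any, form a path or a cycle, consecutive cells being linked by a component with exactly two cells. In particular, a piece has at most two ends.

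A piece can be solved by dynamic programming along its cells. Indeed, cells have bounded size, and each component of $A[X]$ or $A[Y]$ in the piece has two colorings and touches at most two of its cells, which are consecutive.

**The formula.** A *state* of a junction $J$ of $A-Y$ is an $L$-coloring of its shared components. A state *offers* $c\in\{1,2\}$ to a guest if no side of a shared component touched by the guest has color $c$. Guests are plain, so the deleted edges allow a guest to use $c$ exactly when $c$ is offered.

By Claim 6.2 and (R1), exactly one state $\sigma$ offers $1$ to a given guest. The opposite state $\bar\sigma$ offers $2$, and all other states offer nothing. For each guest, and each of the sets $\Delta=\{\sigma\},\{\bar\sigma\},\{\sigma,\bar\sigma\}$, introduce a Boolean variable $[\Delta]$. Its intended meaning is that the state of $J$ lies in $\Delta$. Any two of these sets at $J$ are nested or disjoint. We impose three kinds of clauses.

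1. For disjoint sets $\Delta,\Delta'$ at one junction, add $\neg[\Delta]\vee\neg[\Delta']$.

2. A *situation* at an owner end is either a requirement that the state lie in some $\Delta$, or no requirement. Its *escape literal* is $\neg[\Delta]$ or false, respectively. A situation at a guest end is an offer of one color or of nothing. Its escape literal is $[\Delta]$, where $\Delta$ is the set of states offering a color that this situation does not offer.

   For each piece, and each choice of situations at its ends under which it cannot be colored, add the disjunction of the escape literals.

3. Write $J\to J'$ if the piece owning $J$ has a guest end at $J'$, where possibly $J'=J$. Out-degrees are at most one, so the directed cycles are disjoint. Consider a cycle $J_1\to\dots\to J_k\to J_1$. Let $B_i$ be the piece owning $J_i$, and let $\Theta_i$ be the set $\{\sigma,\bar\sigma\}$ of the guest end of $B_{i-1}$ at $J_i$. Add the clause $\neg[\Theta_1]$ if both of the following hold:
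   - no $B_i$ can be colored with the state of $J_i$ in $\Theta_i$ and nothing offered at $J_{i+1}$;
   - the subgraph of $A$ induced by $B_1\cup\dots\cup B_k$ has no $L$-coloring with the state of every $J_i$ in $\Theta_i$.

   The second condition is tested by the same dynamic programming, around a cycle of cells.

This is a 2-SAT formula computable in polynomial time. An $L$-coloring satisfies it, with the intended meaning of the variables. For a clause of the second kind, if all escape literals were false, the coloring would color the piece under those situations. For the third kind, the first condition gives $[\Theta_i]\Rightarrow[\Theta_{i+1}]$ for all $i$, and the second says that they are not all true.

**From a solution to a coloring.** Take a satisfying assignment. Let $\Delta_J$ be the smallest set at $J$ whose variable is true, or the set of all states if there is none. The clauses of the second kind give:

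> $(\dagger)$ Prescribe any state in $\Delta_{J'}$ at each junction $J'$ where a piece has a guest end. Then the piece can be colored compatibly with these states, so that each junction $J$ it owns gets a state in $\Delta_J$.

Indeed, all the corresponding escape literals are false.

First treat each directed cycle. Suppose that some $\Delta_{J_i}$ is a singleton, or that some $B_i$ can be colored with a state in $\Delta_{J_i}$ when nothing is offered. Then the state of $J_i$ can be fixed in advance, and we color $B_{i-1},B_{i-2},\dots,B_i$ in turn using $(\dagger)$.

Otherwise the clauses of the second kind make every $[\Theta_i]$ true, so $\Delta_{J_i}=\Theta_i$ for all $i$. The first condition in 3 then holds. Since $[\Theta_1]$ is true, the second condition fails, and this gives the required coloring of the cycle.

There are no other cyclic dependencies. Color each remaining piece by $(\dagger)$, once the states at its guest ends are known. This proves Proposition 9. ∎

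## 7. Hardness

**Proposition 10.** *4-Coloring is NP-complete (a) on graphs that are both $(P_6+P_3)$-free and $(P_5+P_3+P_2)$-free, and (b) on $(P_5+P_4)$-free graphs.*

Colors and indices are taken modulo 4. Both constructions consist of a clique $\{p_1,\dots,p_4\}$, four *classes* $V_1,\dots,V_4$, and a stable set $Z$. Make $V_i$ complete to $V_{i+2}\cup\{p_{i+2},p_{i+3}\}$. All further edges are described below.

We may assume that $p_i$ has color $i$. A vertex of $V_i$ is then either *low* (color $i$) or *high* (color $i+1$). An edge from $x\in V_i$ to $y\in V_{i+1}$ forbids exactly that $x$ is high and $y$ is low.

A *switch* $v$ is a clique $\{v_1,\dots,v_4\}$ with $v_i\in V_i$. Its vertices are all high or all low.

A *terminal* for $v$ in $V_i$, of sign $\epsilon=\pm1$, is a new vertex $w\in V_i$. It comes with a new *connector* in $V_{i-\epsilon}$, adjacent to $w$ and $v_{i+2}$. A positive terminal is forced high if $v$ is high. A negative terminal is forced low if $v$ is low. In the other cases the terminal is *free*: its connector can be colored so as to allow both of its colors.

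**Construction (a).** We reduce from 2-colorability of 3-uniform hypergraphs, which is NP-complete [17]. Take a switch for each vertex. For each hyperedge $\{a,b,c\}$ and each sign, add a vertex of $Z$ adjacent to four new terminals of that sign. These are terminals for $a,b,c,c$ in $V_1,V_2,V_3,V_4$, respectively.

If $a,b,c$ are all high or all low, one of these two vertices of $Z$ sees four colors. Otherwise let each terminal be high exactly when its switch is. For some $i$, the terminal in $V_i$ is high and the one in $V_{i+1}$ is low. They have the same color, so both vertices of $Z$ can be colored. Thus the reduction is correct.

**Construction (b).** We reduce from 3-SAT. Take a switch for each literal, with high meaning true. For each pair of opposite literals, add two adjacent positive terminals in $V_1$, one for each literal. Add two adjacent negative terminals in the same way. These can be colored exactly when the two switches disagree.

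For each clause $\ell_1\vee\ell_2\vee\ell_3$, add a vertex of $Z$ adjacent to four new terminals:

- in $V_1$, a positive terminal for $\neg\ell_1$ and a negative terminal for $\ell_2$;
- in $V_3$, a positive terminal for $\neg\ell_3$ and a negative terminal for $\ell_3$.

If the clause is false, this vertex sees four colors. Otherwise some terminal is free and can copy the color of the other terminal in its class. Thus the reduction is correct.

**Induced subgraphs.** In both constructions, $V_i\cup V_{i+1}\cup Z$ induces a $P_5$-free graph. To see this, note that a connector has just one neighbor in this set. So each component is of one of two kinds:

- an edge $v_iv_{i+1}$ of a switch, with pendant connectors;
- a subgraph of one gadget, with at most four vertices: at most one vertex of $Z$, two terminals and one connector.

For an induced path $\Pi$ with at least two vertices, let $R(\Pi)$ be the set of vertices outside $N[V(\Pi)]$. The construction gives three facts.

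1. If $\Pi$ contains some $p_c$, then $R(\Pi)\subseteq V_j\cup Z$ for some $j$. Indeed, the non-neighbors of $p_c$ are $V_{c-1}\cup V_c\cup Z$, and every neighbor of $p_c$ is complete to $V_{c-1}$ or to $V_c$.
2. If $\Pi$ meets $V_i$ and $V_{i+1}$, then $R(\Pi)\subseteq V_i\cup V_{i+1}\cup Z\cup\{p_{i+1}\}$. This set induces a $P_5$-free graph, since $p_{i+1}$ is isolated in it.
3. If $\Pi$ meets $V_i$ and $V_{i+2}$, then $R(\Pi)\subseteq V_{i+1}\cup V_{i+3}\cup Z$.

In (a), each $V_j\cup Z$ induces a $P_3$-free graph. Let $\Pi$ be an induced $P_3$, and let $\Pi'$ be an induced path on at least five vertices in $R(\Pi)$. By facts 1 and 2, $\Pi$ meets two classes $V_i$ and $V_{i+2}$. So $\Pi'$ lies in $V_{i+1}\cup V_{i+3}\cup Z$ and meets both of these classes.

The two classes are complete to each other, so $\Pi'$ has at most three vertices outside $Z$, and they are consecutive. As $Z$ is stable, $\Pi'$ has exactly five vertices. Moreover, $R(\Pi)\cap R(\Pi')\subseteq Z$ contains no edge. So the graph is $(P_6+P_3)$-free and $(P_5+P_3+P_2)$-free.

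In (b), each $V_j\cup Z$ induces a $P_4$-free graph. So does $V_2\cup V_4\cup Z$, which induces a complete bipartite graph plus isolated vertices. Let $\Pi$ be an induced $P_5$. If it contains some $p_c$, then $R(\Pi)$ is $P_4$-free by fact 1.

Otherwise $\Pi$ meets two classes $V_i$ and $V_{i+2}$. If it meets $V_1$ and $V_3$, then $R(\Pi)$ is $P_4$-free by fact 3. If it meets $V_2$ and $V_4$, it must also meet a third class, so $R(\Pi)\subseteq V_j\cup Z$ for some $j$. Hence the graph is $(P_5+P_4)$-free. ∎

## 8. Proofs of Theorems 1 and 2

The algorithms are Propositions 7, 8 and 9. It remains to show that every other $H$ is hard. Hardness of 4-Coloring implies hardness of the other two problems.

By [8, 14] we may assume that $H$ is a disjoint union of paths. Let their orders be $a_1\ge a_2\ge a_3\ge\cdots$, padded with zeros. The following cases are exhaustive.

| Orders | Relation to $H$ | 4-Coloring and Extension | List 4-Coloring |
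|---|---|---|---|
| $a_1\le4$ | $H$ lies in $rP_4$ | P | P |
| $a_1=5,\ a_2\le2$ | $H$ lies in $P_5+rP_2$ | P | P |
| $a_1=5,\ a_2=3,\ a_3\le1$ | $H$ lies in $P_5+P_3+rP_1$ | P | P |
| $a_1=5,\ a_2=3,\ a_3\ge2$ | $H$ contains $P_5+P_3+P_2$ | NP-complete | NP-complete |
| $a_1=5,\ a_2\ge4$ | $H$ contains $P_5+P_4$ | NP-complete | NP-complete |
| $a_1=6,\ a_2\le2$ | $H$ lies in $P_6+rP_2$ | P | NP-complete [11] |
| $a_1=6,\ a_2\ge3$ | $H$ contains $P_6+P_3$ | NP-complete | NP-complete [11] |
| $a_1\ge7$ | $H$ contains $P_7$ | NP-complete [13] | NP-complete [11] |

The hardness entries without a citation follow from Proposition 10. ∎
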